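# The Least Favorable Variogram and Concavity of Gaussian Maxima

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the probability that a Gaussian field with stationary increments and variogram $V$ stays below $(V+R)/2$ is smallest when $V=R$. It follows that the probit of the probability of correct identification, the expected maximum, and the quenched free energy of such a field are concave in the covariance. In particular, the Gaussian Edwards–Anderson model has bounded energy variance per site and no latent heat, in every dimension.

## 1 Introduction

Comparison inequalities for Gaussian vectors go back to Anderson (1955), Slepian (1962), Šidák (1967), and Fernique (1975). They say in which direction a probability or an expected maximum moves when the covariance changes in a prescribed way. Much less is known about the shape of these quantities as functions of the covariance. Three of them have received particular attention:

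1. *The probability of correctly identifying one of several signals in Gaussian noise.* Mulgund (2026a) proved that the regular simplex maximizes it among equal-energy signals; see Mulgund (2026b) and Jin et al. (2026) for stronger forms. These results do not apply when constraints exclude the simplex, as happens when energy is allocated to the coordinates of a fixed code. The mutual information is known to be concave in such an allocation (Payaró and Palomar, 2009).

2. *The expected maximum of a stationary field.* Its square is concave in the spectral measure up to a constant factor. This is the cotype 2 property of the space of almost surely continuous random Fourier series (Marcus and Pisier, 1981).

3. *The quenched free energy of a spin glass.* Auffinger and Chen (2016) showed that the Parisi formula, which is the infinite-volume limit for mixed $p$-spin models, is concave in the squared inverse temperature. No such formula is available in finite volume or for short-range models. There the second derivative is a signed combination of overlap moments, studied by Aizenman and Contucci (1998). The individual correlations need not be monotone in the couplings (Contucci et al., 2008).

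To our knowledge it has remained open whether exact concavity holds in these three settings. We show that it does for every Gaussian field with stationary increments on a finite abelian group. For the first quantity, concavity holds on the probit scale and extends to $\mathbb Z^d$.

All three statements follow from one comparison inequality, Theorem 3.1, which identifies the least favorable covariance for a boundary-crossing problem. Its proof writes a covariance derivative as a sum over the facets of a polyhedron, as in Plackett (1954). The mass of each facet is log-concave in the mean, and a reflection of the index set supplies a second mean at which the mass is the same. This fixes the sign of each term.

Log-concavity of facet masses is also used by Mulgund (2026b), and Jin et al. (2026) compare adjacent facets by a reflection. Both papers argue at a minimizer, whereas our inequality holds at every covariance in the model.

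Section 2 fixes the setting. Section 3 contains the comparison inequality and the concavity results, and Section 4 applies them to spin systems. Proofs are in Appendices A and B. Appendix C verifies the free energy result by a second argument.

## 2 Framework

Throughout, $T$ is either a finite abelian group with at least two elements or $\mathbb Z^d$. A function $V:T\to[0,\infty)$ is a *variogram* if there is a centered Gaussian field $X^V=(X^V_t)_{t\in T}$ with

$$X_0^V=0,\qquad \operatorname{Var}(X_s^V-X_t^V)=V(s-t).$$

A variogram is even, and it determines the law of $X^V$ through

$$\operatorname{Cov}(X^V_s,X^V_t)=\tfrac12\big(V(s)+V(t)-V(t-s)\big).\tag{1}$$

The variograms form a convex cone $\mathfrak V$. Let $\mathfrak V_+$ consist of those that are positive at every $t\ne0$. For finite $T$, we call $V$ *nondegenerate* if $(X_t^V)_{t\neq0}$ has a nonsingular covariance matrix. Singular covariances are allowed unless stated otherwise.

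For $V\in\mathfrak V$ and $R\in\mathfrak V_+$ define

$$G(V,R)=\Pr\Big(X^V_t\le \tfrac12\big(V(t)+R(t)\big)\text{ for all }t\in T\Big),\qquad H(R)=G(R,R).$$

To interpret $H$, take signals $m_t$ with $\|m_s-m_t\|^2=4R(s-t)$, and observe $m_0$ in standard white noise $Z$. The signal $m_0$ is nearest to the observation precisely when $\langle Z,m_t-m_0\rangle/2\le R(t)$ for all $t$. Thus $H(R)$ is the probability that maximum likelihood identifies the signal.

For finite $T$ we also set

$$m(V)=\mathbb E\max_{t\in T}X_t^V,\qquad f(V)=\mathbb E\log\sum_{t\in T}\exp(X_t^V).$$

Adding one centered random variable to all coordinates changes neither quantity. They are therefore also the expected maximum and the free energy of any centered stationary Gaussian field with variogram $V$.

We write $\Phi$ for the standard normal distribution function, with $\Phi^{-1}(0)=-\infty$, and $\varphi_v$ for the $N(0,v)$ density. The derivative in direction $h$ is $\partial_h$, and $\partial_t$ is the partial derivative in coordinate $t$.

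## 3 Gaussian fields with stationary increments: Main results

### 3.1 The least favorable variogram

**Theorem 3.1.** *For every $V\in\mathfrak V$ and $R\in\mathfrak V_+$,*

$$G(V,R)\ge H(R).\tag{2}$$

*The inequality is strict if $T$ is finite, $V\ne R$, and $V+R$ is nondegenerate.*

For a single constraint, (2) is the inequality between the arithmetic and geometric means. The theorem says that $V=R$ remains least favorable when all constraints are imposed together, although the correlations of $X^V$ may be far from those of $X^R$.

**Corollary 3.2.** *If $V\in\mathfrak V$, $R\in\mathfrak V_+$, and $V(t)\le R(t)$ for all $t$, then*

$$\Pr\big(X^V_t\le R(t)\text{ for all }t\big)\ge H(R).$$

This is immediate from $(V+R)/2\le R$. [Slepian's inequality does not apply because the variances differ. Anderson's does not apply because the event is not symmetric and the covariance matrices need not be ordered.]

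**Example 3.1.** *(Dating a break under autocorrelation)* Let

$$y_t=a+\delta\,\mathbf 1(t>0)+u_t,\qquad t\in\mathbb Z,$$

with $a$ and $\delta>0$ known. Suppose $(u_t)$ is a centered stationary Gaussian sequence with $\operatorname{Var}(u_1+\dots+u_n)\le\sigma^2n$ for all $n$. This holds, for example, if the autocovariances are nonnegative and $\sigma^2$ is the long-run variance.

Define $S_0=0$ and $S_t-S_{t-1}=u_t$. Least squares weakly prefers the true break date $0$ to the date $t$ precisely when $-S_t\le\delta|t|/2$. Apply Corollary 3.2 to $X_t=-\delta S_t/(2\sigma^2)$ and $R(t)=\delta^2|t|/(4\sigma^2)$.

The two halves of $X^R-R$ are independent random walks. A random walk $(W_n)$ stays nonpositive with probability $\exp(-\sum_n n^{-1}\Pr(W_n>0))$ (Spitzer, 1956). Since ties have probability zero, the break is dated exactly with probability at least

$$\exp\Big(-2\sum_{n\ge1}n^{-1}\Phi\big(-\delta\sqrt n/(2\sigma)\big)\Big).$$

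Equality holds for independent $N(0,\sigma^2)$ errors, the case studied by Hinkley (1970).

### 3.2 Concavity of the probability of correct identification

Theorem 3.1 represents $H(R)$ as $\min_VG(V,R)$. In $G(V,R)$, the variogram $R$ enters only through the thresholds. This leads to the next result.

**Theorem 3.3.** *The function $\Phi^{-1}\circ H$ is concave on $\mathfrak V_+$. In particular, $H$ is log-concave.*

**Example 3.2.** *(Linear codes)* Let $T\subseteq\{0,1\}^n$ be a nonzero binary linear code. Coordinate $j$ of a codeword $c$ is sent as $(-1)^{c_j}\sqrt{e_j}$, with $e_j>0$, in standard Gaussian noise. Then $R(c)=\sum_je_jc_j$.

The probit of the probability of correct decoding is therefore jointly concave in $(e_1,\dots,e_n)$, so optimal energy allocation is a convex problem. Suppose the permutation group of the code is transitive, as it is for cyclic and Reed–Muller codes. Averaging over this group shows that equal energies are optimal for every total energy.

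**Example 3.3.** *(Integer least squares)* Let $y=A\theta+u$, where $\theta\in\mathbb Z^d$, $A$ has full column rank, and $u$ is standard Gaussian. Here $R(z)=z'A'Az/4$. The probit of the probability that integer least squares recovers $\theta$ is thus concave in the information matrix $A'A$.

**Example 3.4.** *(Pickands constants)* For $T=\mathbb Z^d$, the number $H(R)$ is the discrete Pickands constant of the field $2X^R-2R$. It is also the extremal index of the associated Brown–Resnick field; see (9) below, Dieker and Yakir (2014), and Dębicki and Hashorva (2017). These constants are hence log-concave in the variogram.

### 3.3 Expected maxima and free energies

**Corollary 3.4.** *If $T$ is finite, then $m$, $m^2$, and $f$ are concave on $\mathfrak V$.*

Because $m^2$ is homogeneous of degree one, its concavity means that

$$m(V_0+V_1)^2\ge m(V_0)^2+m(V_1)^2.$$

Equality holds for proportional variograms, so the constant one is sharp.

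**Remark 3.5.** *(Role of the assumptions)*

(i) For finite $T$, the proofs use the group only through the reflections $u\mapsto s+t-u$. These exchange $s$ and $t$ and preserve the law of the increments.

(ii) A nonconstant mean cannot be allowed. For $g\sim N(0,1)$, the function $v\mapsto\mathbb E\log\cosh(h+\sqrt v\,g)$ has second derivative $(3\tanh^2h-1)/(2\cosh^2h)$ at $v=0$. This is positive for large $h$.

## 4 Gaussian spin systems: Consequences for the free energy

Let $T=\{-1,1\}^N$ under coordinatewise multiplication, and write $\sigma_A=\prod_{i\in A}\sigma_i$. For nonempty $A\subseteq\{1,\dots,N\}$, take variances $w_A\ge0$ and independent standard normal variables $g_A$. Define

$$\mathcal E(\sigma)=\sum_A\sqrt{w_A}\,g_A\sigma_A,\qquad F(w)=\mathbb E\log\sum_\sigma e^{\mathcal E(\sigma)}.$$

Let $\langle\cdot\rangle_\beta$ denote the average with weights proportional to $e^{\beta\mathcal E(\sigma)}$. Put

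$$p(\beta)=F(\beta^2w),\qquad W=\sum_Aw_A,\qquad Q(\beta)=\sum_Aw_A\,\mathbb E\langle\sigma_A\rangle_\beta^2 .$$

**Corollary 4.1.** *For every $N$ the following hold:*

1. *$F$ is jointly concave in the variances $(w_A)$. In particular, $p$ is concave as a function of $\beta^2$.*
2. *The overlap $Q(\beta)$ is nondecreasing in $\beta\ge0$.*
3. *For every $\beta\ge0$,*
$$0\le p''(\beta)=\mathbb E\big[\langle\mathcal E^2\rangle_\beta-\langle\mathcal E\rangle_\beta^2\big]\le W-Q(\beta)\le W.$$
4. *Among pair interactions with given total variance $W$, the Sherrington–Kirkpatrick choice $w_{\{i,j\}}=W/\binom N2$ maximizes $F$.*

**Example 4.1.** *(Sherrington–Kirkpatrick model)* Let $\sigma^1,\sigma^2$ be independent samples from the Gibbs measure. Part 2 says that

$$\mathbb E\Big\langle\Big(N^{-1}\sum_i\sigma^1_i\sigma^2_i\Big)^2\Big\rangle_\beta$$

is nondecreasing in $\beta$, for every $N$.

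**Example 4.2.** *(Edwards–Anderson model)* Let the sites form a box in $\mathbb Z^d$, with $w_A=1$ for nearest-neighbor pairs and $w_A=0$ otherwise. Then $W\le dN$, and Part 3 gives $0\le p''/N\le d$.

Let $p_\infty$ be the limit of $p/N$ along growing boxes. Both $p_\infty$ and $d\beta^2/2-p_\infty$ are convex. Hence $p_\infty$ is differentiable, and its derivative is Lipschitz with constant $d$. The energy density therefore has no jump at any temperature, in any dimension. [For discrete spins, the rounding argument of Aizenman and Wehr (1990) is confined to $d\le2$.]

**Remark 4.2.** Centered Gaussian external fields are covered, since $A$ may be a singleton. Deterministic fields are not, by Remark 3.5(ii). We make no claim for non-Gaussian couplings.

## A Appendix: Proof of Theorem 3.1

We use two classical facts.

- **(P)** Marginals of log-concave functions are log-concave (Prékopa, 1973). In particular, every Gaussian distribution function is log-concave.
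- **(H)** If $Y\sim N(0,C)$ with $C$ nonsingular, then $\Pr(Y+\mu\in B)$ is smooth in $(\mu,C)$. Its derivative in the covariance direction $\dot C$ is obtained by applying $\frac12\sum_{s,t}\dot C_{st}\partial_s\partial_t$ in $\mu$ (Plackett, 1954).

We also need a continuity property. Suppose $V_n\to V$ and $q_n\to q$ pointwise, with $q(t)>0$ for $t\neq0$. Then, for finite $S\subseteq T\setminus\{0\}$,

$$\Pr(X^{V_n}\le q_n\text{ on }S)\to\Pr(X^V\le q\text{ on }S).\tag{3}$$

Indeed, the laws converge weakly. Each event $X_t^V=q(t)$ is null, because $X_t^V$ either has a density or is zero.

**Lemma A.1.** *Let $T$ be finite, let $V$ be nondegenerate, and let $R\in\mathfrak V_+$. There are positive numbers $\psi_s$, $s\ne0$, such that*

$$\frac{d}{d\varepsilon}G\big(V+\varepsilon(R-V),R\big)\Big|_{\varepsilon=0}\le-\sum_{s\ne0}\psi_s\frac{(R(s)-V(s))^2}{4V(s)}.$$

**Proof:** Write $X=X^V$, $q=(V+R)/2$, and $D=R-V=2(q-V)$. For a function $h$ on $T$, let $h^s(t)=h(t-s)$. For $\mu\in\mathbb R^T$ define

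$$P(\mu)=\Pr(X_t+\mu_t\le\mu_0\text{ for all }t\ne0),\qquad \Psi_s=-\partial_sP\quad(s\ne0).$$

Then $G(V,R)=P(-q)$. Set $\psi_s=\Psi_s(-q)$.

*Step 1: The derivative.* Adding a constant to $\mu$ does not change $P$, so $\sum_t\partial_tP=0$. By (1) and (H), the change of covariance contributes

$$\frac14\sum_{s,t}\big(D(s)+D(t)-D(t-s)\big)\partial_s\partial_tP=\frac14\sum_{s\ne0}\partial_{D^s-D}\Psi_s .$$

Here the term $D(s)$ vanishes upon summation over $t$. The thresholds move at rate $D/2$. The derivative in the lemma therefore equals

$$\sum_{s\ne0}\Big[\tfrac12\partial_{q^s-q}\Psi_s(-q)-\tfrac12\partial_{V^s-V}\Psi_s(-q)+\big(q(s)-V(s)\big)\psi_s\Big].\tag{4}$$

*Step 2: Factorization of $\Psi_s$.* Fix $s\ne0$, and put $v=V(s)$ and $r=q(s)$. Regression on $X_s$ gives $X_t=a_tX_s+U_t$, where $U$ is independent of $X_s$ and

$$a_t=\frac{V(t)+v-V(t-s)}{2v}.$$

Conditioning on $X_s=\mu_0-\mu_s$ yields

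$$\Psi_s(\mu)=\varphi_v(\mu_0-\mu_s)\,K(\mu),\tag{5}$$

where

$$K(\mu)=\Pr\big(U_t\le\theta_t(\mu)\text{ for all }t\ne0,s\big),\qquad \theta_t(\mu)=(1-a_t)\mu_0+a_t\mu_s-\mu_t.$$

By nondegeneracy, $K$ is smooth and positive, so $\psi_s>0$. By (P), $K$ is log-concave. [If $|T|=2$, then $K=1$.]

*Step 3: Reflection.* The field $X'_t=X_{s-t}-X_s$ vanishes at $0$ and has variogram $V$. It thus has the law of $X$. Since $X'_s=-X_s$ and $a_{s-t}=1-a_t$, its residuals are

$$X'_t-a_tX'_s=X_{s-t}-a_{s-t}X_s=U_{s-t}.$$

Hence $(U_{s-t})_t$ and $(U_t)_t$ have the same law.

For $\mu'_t=\mu_{s-t}$ we have $\theta_t(\mu')=\theta_{s-t}(\mu)$, and consequently $K(\mu')=K(\mu)$. As $q$ is even, this gives $K(-q^s)=K(-q)$.

*Step 4: The two directional derivatives.* Let $\mu(\tau)=-q-\tau(q^s-q)$ for $0\le\tau\le1$. The concave function $\log K(\mu(\tau))$ takes the same value at both endpoints. Its derivative at $\tau=0$ is therefore nonnegative.

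Furthermore, $\mu_0(\tau)-\mu_s(\tau)=(1-2\tau)r$. The first factor in (5) thus has logarithmic derivative $2r^2/v$ at $\tau=0$. It follows that

$$\partial_{q^s-q}\Psi_s(-q)\le-\frac{2r^2}{v}\psi_s.\tag{6}$$

Next, $(V^s-V)(t)=v(1-2a_t)$, with $a_0=0$ and $a_s=1$. Moving $\mu$ in this direction leaves every $\theta_t$ unchanged and increases $\mu_0-\mu_s$ at rate $2v$. Hence

$$\partial_{V^s-V}\Psi_s(-q)=-2r\psi_s.\tag{7}$$

By (6) and (7), the summand in (4) is at most

$$\psi_s\big(-r^2/v+r+r-v\big)=-\psi_s(r-v)^2/v.$$

Since $r-v=(R(s)-V(s))/2$, the lemma follows. ∎

**Proof of Theorem 3.1 for finite $T$:** Suppose first that $V+R$ is nondegenerate. Then so is $V_\lambda=(1-\lambda)V+\lambda R$ for $0<\lambda<1$, and $dV_\lambda/d\lambda=(R-V_\lambda)/(1-\lambda)$.

If $V\ne R$, Lemma A.1 shows that $G(V_\lambda,R)$ is strictly decreasing on $(0,1)$. It is continuous on $[0,1]$ by (3). Thus $G(V,R)>H(R)$.

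In general, add $\varepsilon\mathbf 1(t\ne0)$ to both $V$ and $R$. This is the variogram of white noise, which is nondegenerate. Now let $\varepsilon\downarrow0$ and use (3). ∎

To pass to $\mathbb Z^d$ we need a standard representation. We include its proof for completeness.

**Lemma A.2.** *Let $R\in\mathfrak V_+$ and let $S\subseteq T$ be finite and nonempty. Then*

$$M_S(R):=\mathbb E\max_{t\in S}e^{2X^R_t-2R(t)}=\sum_{s\in S}\Pr\big(X^R_t\le R(t)\text{ for all }t\in S-s\big).\tag{8}$$

*If $T=\mathbb Z^d$ and $B_n=\{-n,\dots,n\}^d$, then*

$$H(R)=\lim_{n\to\infty}|B_n|^{-1}M_{B_n}(R),\tag{9}$$

*and $H(R+D)\ge H(R)$ for every $D\in\mathfrak V$.*

**Proof:** Write $X=X^R$. The maximizer in (8) is almost surely unique, because $R\in\mathfrak V_+$. Split the expectation according to the maximizer $s$.

Under the probability with density $e^{2X_s-2R(s)}$, the mean of $X_t$ is shifted by $2\operatorname{Cov}(X_s,X_t)$. By (1), the term belonging to $s$ is therefore

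$$\Pr\big(X_t-X_s\le R(t-s)\text{ for all }t\in S\big).$$

Stationarity of the increments gives (8).

Each summand in (8) is at least $H(R)$. If $s+B_k\subseteq S$, it is at most $\Pr(X\le R\text{ on }B_k)$, which decreases to $H(R)$ as $k\to\infty$. For fixed $k$, the proportion of such $s$ in $B_n$ tends to one. This proves (9).

Finally, realize $X^{R+D}$ as $X^R+X^D$ with independent summands. Each factor $e^{2X_t^D-2D(t)}$ has mean one. Jensen's inequality, conditionally on $X^R$, gives $M_S(R+D)\ge M_S(R)$. Now apply (9). ∎

**Proof of Theorem 3.1 for $T=\mathbb Z^d$:**

*Step 1: Periodic approximation.* For $\eta>0$,

$$e^{-\eta V(s-t)}=\mathbb E\exp\big(i\sqrt{2\eta}\,(X^V_s-X^V_t)\big)$$

is positive definite. By Herglotz's theorem there is a probability measure $\nu_\eta$ on $[0,2\pi)^d$ such that

$$\frac{1-e^{-\eta V(t)}}{\eta}=\frac1\eta\int\big(1-\cos\langle\omega,t\rangle\big)\,d\nu_\eta(\omega).$$

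For even $n$, take $\eta=n^{-1/2}$ and round each coordinate of $\omega$ to a multiple of $2\pi/n$. Call the resulting function $V_n$. It is a nonnegative combination of functions $1-\cos\langle\omega,t\rangle$, and hence a variogram on $(\mathbb Z/n\mathbb Z)^d$. The rounding error is at most $2\pi\|t\|_1/\sqrt n$, so $V_n\to V$ pointwise. Construct $R_n$ in the same way.

Let $D(t)=\|t\|_1$, and let $D_n$ be the graph distance to $0$ on $(\mathbb Z/n\mathbb Z)^d$. Both are variograms. For $d=1$, $D$ belongs to a two-sided random walk, and $D_n$ belongs to $2^{-1/2}\sum_{j=1}^{n/2}\xi_{t+j}$, where the $\xi_j$ are independent standard normal variables indexed modulo $n$. For general $d$, add independent copies.

*Step 2: Passage to the limit.* Fix $\varepsilon>0$ and put $\tilde R_n=R_n+\varepsilon D_n$. For $n>2k$, the finite case and the union bound give

$$\Pr\big(X^{V_n}\le\tfrac12(V_n+\tilde R_n)\text{ on }B_k\big)\ge\Pr\big(X^{\tilde R_n}\le\tilde R_n\text{ on }B_k\big)-\sum_{t\in\mathbb Z^d\setminus B_k}\Phi\big(-\sqrt{\varepsilon\|t\|_1}\big).$$

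Let $n\to\infty$, using (3), and then let $k\to\infty$. Together with Lemma A.2, this gives

$$G(V,R+\varepsilon D)\ge H(R+\varepsilon D)\ge H(R).$$

As $\varepsilon\downarrow0$, the events defining the left side decrease to the event defining $G(V,R)$. ∎

## B Appendix: Proofs for Sections 3.2, 3.3, and 4

**Proof of Theorem 3.3:** Ehrhard's (1983) inequality states that

$$\Phi^{-1}\big(\gamma((1-\lambda)A_0+\lambda A_1)\big)\ge(1-\lambda)\Phi^{-1}(\gamma(A_0))+\lambda\Phi^{-1}(\gamma(A_1))$$

for standard Gaussian measure $\gamma$, convex sets $A_0,A_1$, and $0<\lambda<1$.

Let $R=(1-\lambda)R_0+\lambda R_1$ with $R_0,R_1\in\mathfrak V_+$. We may assume that $H(R_0)$ and $H(R_1)$ are positive. For finite nonempty $S\subseteq T\setminus\{0\}$, write $(X_t^R)_{t\in S}=LZ$ with $Z$ standard Gaussian. Define

$$A_i=\big\{z:(Lz)_t\le\tfrac12(R(t)+R_i(t))\text{ for all }t\in S\big\}.$$

Theorem 3.1 gives $\gamma(A_i)\ge G(R,R_i)\ge H(R_i)$. Every point of $(1-\lambda)A_0+\lambda A_1$ satisfies $Lz\le R$ on $S$. Therefore

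$$\Phi^{-1}\big(\Pr(X^R\le R\text{ on }S)\big)\ge(1-\lambda)\Phi^{-1}(H(R_0))+\lambda\Phi^{-1}(H(R_1)).$$

Let $S$ increase to $T\setminus\{0\}$. Log-concavity of $H$ follows because $\log\Phi$ is concave and increasing. ∎

**Proof of Corollary 3.4:** For $V\in\mathfrak V_+$, equation (8) with $S=T$ gives, as $\varepsilon\downarrow0$,

$$|T|\,H(\varepsilon^2V)=\mathbb E\max_te^{2\varepsilon X_t^V-2\varepsilon^2V(t)}=1+2\varepsilon m(V)+O(\varepsilon^2).$$

Thus $m$ is the pointwise limit of the concave functions $(2\varepsilon)^{-1}\log(|T|H(\varepsilon^2V))$. By continuity, $m$ is concave on all of $\mathfrak V$.

If $V_0,V_1\ne0$, then $c_i=m(V_i)^2>0$ and $m(V_i/c_i)=1$. Concavity gives $m\big((V_0+V_1)/(c_0+c_1)\big)\ge1$, that is, $m(V_0+V_1)^2\ge c_0+c_1$. Being superadditive and homogeneous of degree one, $m^2$ is concave.

For $f$, let $b_n=\sqrt{2\log n}$. On the group $T\times\mathbb Z/n\mathbb Z$ consider the field $X^V_t+b_n\xi_{t,j}$, where the $\xi_{t,j}$ are independent standard normal variables, independent of $X^V$. It has stationary increments, and its variogram is affine in $V$. Its expected maximum $m_n(V)$ is hence concave in $V$.

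For suitable constants $\ell_n$, the variables $b_n\max_j\xi_{t,j}-\ell_n$ converge in law to a standard Gumbel variable, and their first absolute moments converge as well (Pickands, 1968). They can thus be coupled to converge in $L^1$ to independent Gumbel variables $\Gamma_t$.

For fixed $x$, the variable $\max_t(x_t+\Gamma_t)$ has the law of $\log\sum_te^{x_t}+\Gamma_0$. Hence

$$m_n(V)-\ell_n\to f(V)+\mathbb E\Gamma_0,$$

and $f$ is concave. ∎

**Proof of Corollary 4.1:** We have

$$\operatorname{Var}\big(\mathcal E(\sigma)-\mathcal E(\sigma')\big)=2\sum_Aw_A\big(1-(\sigma\sigma')_A\big).$$

So $\mathcal E$ has stationary increments, with a variogram that is linear in $w$. Part 1 follows from Corollary 3.4.

Gaussian integration by parts gives

$$p'(\beta)=\mathbb E\langle\mathcal E\rangle_\beta=\beta\big(W-Q(\beta)\big).$$

Thus $(W-Q(\beta))/2$ is the derivative of the concave function $v\mapsto F(vw)$ at $v=\beta^2$. This proves Part 2.

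Differentiating again yields $p''=W-Q-\beta Q'\le W-Q$. Differentiating $\mathbb E\langle\mathcal E\rangle_\beta$ directly identifies $p''$ with the expected Gibbs variance. This proves Part 3.

Finally, $F$ is invariant under permutations of the sites. Part 4 follows from Part 1 by averaging $w$ over all permutations. ∎

## C Appendix: A direct verification of the concavity of $f$

The reflection argument can also be applied to $f$ directly. Let $T$ be finite, and put

$$\Lambda(x)=\log\sum_te^{x_t},\qquad \pi_t(x)=e^{x_t-\Lambda(x)}.$$

Let $V_\lambda=V_0+\lambda D$ be a segment in $\mathfrak V$, and write $X=X^{V_\lambda}$.

Since $\sum_t\partial_t\Lambda=1$, every higher derivative of $\Lambda$ sums to zero over any one of its indices. Two applications of the Gaussian interpolation formula, together with (1), give

$$\frac{d^2}{d\lambda^2}f(V_\lambda)=\frac1{16}\,\mathbb E\,J(X),\qquad J=\sum_{s,t,u,v}D(s-t)D(u-v)\,\partial_s\partial_t\partial_u\partial_v\Lambda .$$

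Set $h^{st}(u)=D(u-s)-D(u-t)$, and expand $\sum_{s,t}\partial^2_{h^{st}}\partial_s\partial_t\Lambda$. The product $D(u-s)D(v-s)$ contributes zero upon summation over $t$. Likewise, $D(u-t)D(v-t)$ contributes zero upon summation over $s$. Each of the two cross terms contributes $-J$.

Since $h^{ss}=0$ and $\partial_s\partial_t\Lambda=-\pi_s\pi_t$ for $s\ne t$, we obtain

$$\frac{d^2}{d\lambda^2}f(V_\lambda)=\frac1{32}\sum_{s\ne t}k_{st}''(0),\qquad k_{st}(\tau)=\mathbb E\big[(\pi_s\pi_t)(X+\tau h^{st})\big].$$

The function $\pi_s\pi_t$ is log-concave, so $k_{st}$ is log-concave by (P). The reflection $u\mapsto s+t-u$ preserves $\pi_s\pi_t$ and the law of the increments of $X$, and it changes the sign of $h^{st}$. Hence $k_{st}$ is even. It therefore has a maximum at zero, and $k_{st}''(0)\le0$. ∎
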